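\documentclass[10pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem*{rmkintro}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\cris}{\mathrm{cris}}
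\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[The Tate conjecture for Siegel modular threefolds]{The Tate conjecture for Siegel modular threefolds and elliptic modular surfaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tate conjecture for the Siegel modular threefold of level $N$ over finite fields of characteristic $p\nmid 2N$. For a set of primes $p$ of density one, we also prove it for the elliptic modular surface of level $N$, which gives the conjecture of Birch and Swinnerton-Dyer for the universal elliptic curve. The points predicted by modular forms with complex multiplication are constructed by extending sections of an abelian scheme from the supersingular locus of a unitary Shimura fourfold.
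\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The conjecture of Tate on algebraic cycles over finite fields dates from the 1960s and is open in general even for divisors. It is known for divisors on abelian varieties and on varieties dominated by products of curves \cite{Tat66a,Tat94}, and for K3 surfaces in odd characteristic \cite{ASD,Mad}; a proof for abelian varieties in all codimensions is given in the recent preprint \cite{OAI}. For an elliptic surface it is equivalent to the conjecture of Birch and Swinnerton-Dyer for the generic fibre \cite{Tat66b,Mil75}. Modular varieties were among the first test cases, because automorphic forms describe their Tate classes. Shioda \cite{Shi72} showed that the universal elliptic curve of level $N$ has rank zero in characteristic zero. He then found \cite{Shi75} that for $N=4$ the rank is two in characteristic $p\equiv 3\bmod 4$. This jump is caused by a cusp form of weight three with complex multiplication (CM), and the Tate conjecture predicts a similar jump for every such form. Ulmer \cite{Ulm} found the analogous prediction over Igusa curves.

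For the special fibres of many Shimura varieties, the works \cite{Langer,TX,XZ} show that, under a genericity hypothesis on the automorphic representation, the Tate classes are spanned by components of the supersingular locus. The classes coming from CM forms are of a different nature: on an elliptic modular surface the supersingular locus is a union of fibres and accounts for none of them. The same classes occur on Siegel modular threefolds. These satisfy the Tate conjecture in characteristic zero by a theorem of Weissauer \cite{Wei}, but they carry holomorphic $2$-forms given by binary theta series, and these produce Tate classes modulo $p$ which do not lift.

In this paper we show that the Tate classes attached to CM forms of weight three are algebraic, in every level and at every odd prime not dividing the level. We deduce the Tate conjecture for Siegel modular threefolds at all such primes. We do not show that these varieties are dominated by products of curves, and our points are not given by formulas.

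\subsection{Main results}
Let $N\geq 3$, let $p\nmid 2N$ be a prime and put $k=\bar{\Ff}_p$. Let $\bar A_N$ be Igusa's smooth compactification of the moduli space of principally polarised abelian surfaces with symplectic level $N$ structure.

\begin{thmintro}[Siegel threefolds, Theorem \ref{thmsiegel}]
Let $\Ff_q\subset k$ contain the $N$-th roots of unity. Then $\bar A_N/\Ff_q$ satisfies the Tate conjecture in every codimension and for every $\ell\neq p$. So does every smooth projective threefold over $\Ff_q$ dominated by $\bar A_N$.
\end{thmintro}

Let $X_N$ be the modular curve of full level $N$, let $E\to X_N$ be the universal elliptic curve and let $\bar E_N$ be the elliptic modular surface. For an imaginary quadratic field $K$, let $S_3(N)_K\subset S_3(\Gamma(N))$ be the space of cusp forms with CM by $K$.

\begin{thmintro}[Elliptic modular surfaces, Theorem \ref{thmell}]
For every $p\nmid 2N$ we have
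\[
\rank E(k(X_N))\geq 2\sum_{K:\ p\text{ inert in }K}\dim S_3(N)_K .
\]
For $p$ outside a set of density zero, depending on $N$, this is an equality and $\bar E_N$ satisfies the Tate conjecture. For these primes the full conjecture of Birch and Swinnerton-Dyer holds for $E$ over $\Ff_q(X_N)$, for every $\Ff_q$ as above.
\end{thmintro}

For example, let $N>3$ be a prime congruent to $3$ modulo $4$ and let $h$ be the class number of $K=\Q(\sqrt{-N})$. There are $h$ newforms of weight three and level $N$ with CM by $K$. For every odd $p$ inert in $K$ they give $2h$ independent points, already over $X_1(N)$.

\begin{rmkintro}[The excluded primes]
The primes excluded in the second theorem are those at which a newform of weight three \emph{without} CM has a Frobenius eigenvalue equal to $p$ times a root of unity. We prove nothing about the corresponding classes. No prime needs to be excluded for this reason in the first theorem, because such newforms do not contribute to $H^2(\bar A_N)$.
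\end{rmkintro}

To pass from surfaces to threefolds we prove the following general result.

\begin{thmintro}[Theorem \ref{thmlef}]
Let $Y$ be a smooth projective threefold over a finite field, let $Z\subset Y$ be any ample effective divisor and let $S\to Z_{\mathrm{red}}$ be a resolution of singularities. A crystalline Tate class in $H^2(Y)$ is algebraic if its pullback to $S$ is algebraic.
\end{thmintro}

The closest earlier results are due to de Jong \cite{dJ} and Morrow \cite{Mor}. They showed, using smooth hyperplane sections, that the Tate conjecture for all surfaces implies the Tate conjecture for divisors in all dimensions, and we take from them the idea of extending line bundles along thickenings with the help of a $p$-adic class. In our application the divisor is prescribed and reducible. We must also deal with $\Q_p$-linear combinations of line bundles, for which formal lifting theorems can fail \cite{LP}.

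\subsection{Strategy}
Fix $K$ and a prime $p$ inert in $K$. The modular curve maps to a unitary Shimura variety $Y$ of signature $(4,1)$, in such a way that $E$ is a factor of the pullback of the universal abelian scheme $\cA$. The theta series of Kazhdan, Shimura and Borel--Wallach \cite{Kaz,Shim,BW} give classes in $H^1(Y,V_\ell\cA)$, and their restrictions to the modular curve account for all forms of weight three with CM by $K$. It is therefore enough to construct sections of $\cA$ over $Y_k$.

The advantage of $Y_k$ is that it contains a supersingular surface $Z$ which is a complete intersection of ample divisors, cut out by two Hasse invariants. Over a cover of $Z$ the abelian scheme is isogenous to a constant one, so Tate's isogeny theorem provides all the expected sections. After multiplication by a power of $p$ these extend to the formal neighbourhood of $Z$, and then to $Y_k$.

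On $\bar A_N$ there is an ample divisor whose components are elliptic modular surfaces or are dominated by products of curves. A Tate class on $\bar A_N$ restricts into the CM part of the former, so it is algebraic on this divisor $Z$. It then defines an element of $\Pic(nZ)\otimes\Z_p$ for all $n$. Since Frobenius extends the $p^e$-th power of any line bundle from $Z$ to $p^eZ$, a non-algebraic class would give, by Minkowski's theorem, line bundles on $nZ$ of size $o(n)$ which are far from $\Pic(\bar A_N)$. We exclude this by counting sections.

\subsection{Outline of the paper}
In $\S$\ref{secprelim} we recall what we need on Tate classes and on the three moduli spaces. The theta classes and the Hasse invariants are constructed in $\S$\ref{sectheta}. The two Lefschetz theorems are proved in $\S$\ref{seclef}, which does not involve modular varieties. We deduce the main results in $\S$\ref{sectate}.

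\section{Preliminaries}\label{secprelim}
Throughout, $p$ is an odd prime, $k=\bar\Ff_p$, $W=W(k)$ and $\ell\ne p$ is a prime. We fix an embedding $W\hookrightarrow\C$ and an isomorphism $\bar\Q_\ell\simeq\C$. All levels are at least $3$ and prime to $p$.

\subsection{Tate classes and Kummer classes}\label{secTate}
Let $T$ be smooth and projective over $\Ff_q$. The Tate conjecture in codimension $i$ asserts that the Galois invariants of $H^{2i}(T_k,\Q_\ell(i))$ are spanned by cycle classes. Write $H^2_{\cris}(T)$ for crystalline cohomology with $p$ inverted. We use the following facts on the case $i=1$.
\begin{itemize}
\item[(T1)] It is independent of $\ell$ and equivalent to the surjectivity of $\Pic(T)\otimes\Q_p\to H^2_{\cris}(T)^{F=p}$. It may be checked after a finite extension of $\Ff_q$. See \cite{Tat94} and \cite[$\S$4]{Mor}.
\item[(T2)] It holds for products of curves, and it passes from $T$ to any smooth projective variety dominated by $T$ \cite[$\S$5]{Tat94}.
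\item[(T3)] There is a functorial isomorphism $(\varprojlim_j H^2_{\mathrm{fl}}(T,\mu_{p^j}))[1/p]\simeq H^2_{\cris}(T)^{F=p}$, compatible with Chern classes \cite[II.5]{Ill}, \cite{Mil86}.
\end{itemize}

Now let $T$ be any scheme of finite type over $k$ and let $\cA\to T$ be an abelian scheme. Both descend to a finite field, whose Frobenius acts on $H^1(T,V_\ell\cA)$. We denote by $H^1(T,V_\ell\cA)^{\Tate}$ the sum of the generalised eigenspaces whose eigenvalue is a root of unity, and by $\pr$ the projection onto it along the other generalised eigenspaces. These are independent of the model and functorial. The Kummer sequence gives a map
\[
\kappa:\cA(T)\otimes\Q_\ell\longrightarrow H^1(T,V_\ell\cA)^{\Tate}.
\]

\begin{lemma}\label{lemkummer}
If $T$ is reduced, then $\kappa$ is injective.
\end{lemma}
\begin{proof}
Sections are determined by their values at the generic points of $T$, and every $k$-point of an abelian variety over $k$ is torsion. So $\cA(T)$ is finitely generated modulo torsion by the Lang--N\'eron theorem. The claim follows since $\cA(T)/\ell^n\to H^1(T,\cA[\ell^n])$ is injective for all $n$.
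\end{proof}

Finally, suppose that $T$ is the complement of a relative normal crossings divisor in a smooth proper $W$-scheme. Every lisse sheaf $\mathcal F$ on $T$ is tame along the boundary, and there are isomorphisms, compatible with pullback,
\begin{equation}\label{eq:sp}
H^i(T_k,\mathcal F)\xleftarrow{\ \simeq\ }H^i(T,\mathcal F)\xrightarrow{\ \simeq\ }H^i(T_\C,\mathcal F)
\end{equation}
(see \cite[XIII, 2.1.11]{SGA7}).

\subsection{Modular curves and CM forms}\label{secmod}
Let $X_N/W$ be the open modular curve with $X_N(\C)=\Gamma(N)\backslash\mathfrak H$. By \eqref{eq:sp},
\[
\HH_N:=H^1(X_{N,k},V_\ell E)\otimes_{\Q_\ell}\C=H^1(\Gamma(N),\C^2).
\]
A form $f$ of weight three defines the class $[f]$ of $f(\tau)\binom{\tau}{1}d\tau$. The classes $[f]$ and $\overline{[f]}$, for $f\in S_3(\Gamma(N))$, span the parabolic cohomology $\PP_N\subset\HH_N$, which has dimension $2\dim S_3(\Gamma(N))$.

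The space $S_3(\Gamma(N))$ has a basis consisting of forms $g(d\tau/N)$, where $g$ is a newform of level dividing $N^2$ and $d\mid N^2$. Let $S_3(N)_K$ be the span of those for which $g$ has CM by $K$. It is zero unless the discriminant of $K$ divides $N^2$. We obtain a decomposition, defined over $\Q$,
\begin{equation}\label{eq:dec}
\PP_N=\PP_N'\oplus\PP_N^{\mathrm{CM}},\qquad \PP_N^{\mathrm{CM}}=\bigoplus_K\PP_{N,K},\qquad \dim\PP_{N,K}=2\dim S_3(N)_K ,
\end{equation}
where $\PP'_N$ comes from the newforms without CM. By \cite{Del}, an open subgroup of the Galois group of $\Q$ acts on each summand as a direct sum of representations $\rho_g(1)$, for the corresponding newforms $g$. The Frobenius eigenvalues at $p$ are, up to roots of unity, positive powers of the numbers $\alpha/p$, where $\alpha$ is a root of the Hecke polynomial of $g$ at $p$.

Suppose that $g$ has CM by $K$. If $p$ is inert, then $a_p(g)=0$ and $\alpha/p$ is a root of unity. If $p=\mathfrak p\bar{\mathfrak p}$ splits, then $\alpha$ generates the ideal $\mathfrak p^2$ or $\bar{\mathfrak p}^2$, so $\alpha/p$ is not a root of unity. Hence
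\begin{equation}\label{eq:cmtate}
(\PP_N^{\mathrm{CM}})^{\Tate}=\bigoplus_{K:\ p\text{ inert in }K}\PP_{N,K}.
\end{equation}
If a newform $g$ of weight at least two has no CM, then $\rho_g$ is irreducible on every open subgroup, and the Zariski closure of its image is $\mathrm{GL}_2$ \cite{Rib}. In particular the eigenvalues $a_r(g)$, for primes $r\equiv 1\bmod N$ with $r\neq p$, distinguish the forms with CM from those without. So the projection of $\PP_N$ onto $\PP_N^{\mathrm{CM}}$ is a polynomial with rational coefficients in the corresponding Hecke operators.

Let $B$ be a smooth projective surface over $W$ which contains $E$ as a fibrewise dense open subscheme, for instance $B=\bar E_N$. Let $\NS_0(B)\subset \NS(B_k)_\Q$ be the image of $\NS(B_\C)_\Q$. The image of $H^2(B)$ in $H^2(E)$ is the sum of $\PP_N$ and the line spanned by the zero section, and the Hodge types of $\PP_N$ in $H^2$ are $(2,0)$ and $(0,2)$ \cite{Shi72}. Therefore
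\begin{equation}\label{eq:surf}
H^2(B_k,\bar\Q_\ell(1))/\NS_0(B)_{\bar\Q_\ell}\simeq\PP_N .
\end{equation}
Under this isomorphism the closure of a section $s\in E(X_{N,k})=E(k(X_N))$ has class $\pm\kappa(s)$.

\subsection{Unitary Shimura varieties and moduli interpretation}\label{secunit}
Let $K=\Q(\sqrt{-d})\subset\C$ have discriminant $-d$, and assume that $p$ is inert in $K$. Let $V=V_1\oplus V_2$, where $V_1=K\otimes\Q^2$ and $V_2=K^3$, with the skew-hermitian forms
\[
(x\otimes u,y\otimes v)\mapsto x\bar y\det(u,v),\qquad (x,y)\mapsto\pm\sqrt{-d}\,\textstyle\sum x_i\bar y_i .
\]
Let $\psi$ be the trace of their sum. The lattice $\Lambda=\Oo_K^5$ is self-dual at $p$ for $\psi$. Let $E_0/W$ be an elliptic curve with an action of $\Oo_K$ and with $E_0(\C)=\C/\Oo_K$. We choose the sign so that $\psi$ polarises the abelian scheme
\[
(E\otimes_\Z\Oo_K)\times E_0^3\longrightarrow X_M ,
\]
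on which $\Oo_K$ acts with signature $(4,1)$. This family defines a morphism $\iota:X_M\to Y_M$ over $W$ to a connected component $Y_M$ of the PEL moduli scheme of type $(\Lambda,\psi)$ and principal level $M$. Let $\cA\to Y_M$ be the universal abelian scheme.

The scheme $Y_M$ is smooth of relative dimension $4$. Put $G=\SU(V)$. Then $Y_M(\C)=\Gamma_M\backslash\mathfrak D$, where $\mathfrak D$ is the complex $4$-ball and $\Gamma_M\subset G(\Q)$ is the principal congruence subgroup. The map $\iota$ is induced by $\SL_2=\SU(V_1)\subset G$, and the homology of $\cA$ is the local system $V$.

By \cite[Theorems 6.4.1.1 and 7.2.4.1]{Lan}, $Y_M$ has a smooth compactification over $W$ with relative normal crossings boundary. Thus $Y_{M,k}$ is connected and \eq{}\eqref{eq:sp} applies. Moreover, $Y_{M,k}$ is the complement of a finite set in a normal projective variety $Y^*$, and a power of the determinant $\lambda$ of the Hodge bundle extends to an ample line bundle on $Y^*$.

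\subsection{Siegel threefolds and compactifications}\label{secsiegel}
Let $A_N$ be the moduli space of principally polarised abelian surfaces with symplectic level $N$ structure. Its toroidal compactification $\bar A_N$, for the standard cone decomposition, is smooth and projective over $\Z[1/N,\zeta_N]$. The boundary is a relative normal crossings divisor. Over $W$, its normalisation is a disjoint union of surfaces $B$ as in $\S$\ref{secmod}. See \cite[IV.6.7 and V.5.8]{FC}.

\begin{lemma}\label{lemample}
There is an ample effective divisor on $\bar A_{N,k}$ each of whose components is a boundary component or is dominated by a product of curves.
\end{lemma}
\begin{proof}
Igusa's cusp form $\chi_{10}$ has coprime integer Fourier coefficients, and over $\C$ its zero locus in $A_N$ is the locus of products of elliptic curves \cite{Igu}. Its divisor on $A_{N,W}$ is therefore flat over $W$. The product locus is closed, so $\chi_{10}$ vanishes on $A_{N,k}$ only at products. The product locus is dominated by copies of $X_N\times X_N$.

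By \cite[V.5.8]{FC}, $\bar A_N$ is a normalised blow-up of the minimal compactification along its boundary. So there is an effective boundary divisor $D$ such that $\lambda^{10m}(-D)$ is ample for all large $m$. As $\chi_{10}$ vanishes on every boundary component, $m\operatorname{div}(\chi_{10})-D$ is effective for large $m$.
\end{proof}

\section{Theta classes and Hasse invariants}\label{sectheta}
In this section $K$ is as in $\S$\ref{secunit}.

\subsection{Theta classes}
For a Schwartz function $\phi$ on the finite adeles $\A_{K,f}$, consider the cusp form of weight three
\[
\theta_\phi(\tau)=\sum_{x\in K}\phi(x)\,x^2e^{2\pi i\Nm(x)\tau}.
\]
We say that $\phi$ is \emph{unramified at $p$} if $\phi=1_{\Oo_K\otimes\Z_p}\otimes\phi^p$. The classes in the following proposition are those of \cite[Chapter VIII]{BW}. We give the construction because we need their level and their restriction.

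\begin{prop}\label{proptheta}
Let $\phi$ be unramified at $p$. For some $M$ prime to $p$, there are a class $c\in H^1(Y_{M,k},V_\ell\cA)\otimes\C$ and an element $u\in\Hom(\iota^*\cA,E)\otimes\C$ such that $u_*\iota^*c=[\theta_\phi]$. The same holds for $\overline{[\theta_\phi]}$.
\end{prop}
\begin{proof}
By \eqref{eq:sp} we may work with Betti cohomology. The second statement then follows from the first by complex conjugation.

Let $\cS=\cS_\infty\otimes\cS_f$ be the smooth adelic Weil representation attached to $(V,\psi)$, and let $\Theta:\cS\to\C$ be the theta functional. The metaplectic extension splits over $G(\A)$, and $\Theta$ is $G(\Q)$-invariant (\cite{Kaz}, \cite[Proposition 3.1.1]{GR}). The decomposition $V=V_1\oplus V_2$ gives $\cS=\cS_1\hat\otimes\cS_2$ and $\Theta=\Theta_1\otimes\Theta_2$. As $\SL_2(\A)$ has no non-trivial character, it acts only on the first factor, through the usual Weil representation on $\cS_1=\cS(\A_K)$ for the norm form. Here $\Theta_1$ is summation over $K$.

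Let $C_\infty\subset G(\R)$ be the stabiliser of the point $\iota(i)$, and let $\mathfrak g=\mathfrak c\oplus\mathfrak p^+\oplus\mathfrak p^-$ be the corresponding decomposition of the complexified Lie algebra. Write $V\otimes_\Q\C=U\oplus U^*$, so that $\mathfrak g=\mathfrak{sl}(U)$. After possibly exchanging $U$ and $U^*$, there is a basis $u_0,\dots,u_4$ of $U$ such that $u_0,u_1$ lie in $V_{1,\C}$, the others lie in $V_{2,\C}$, and $\mathfrak p^+$ is spanned by the elementary matrices $e_{j0}$ for $1\le j\le4$. In the Fock model \cite[VIII.2]{BW}, the $C_\infty$-finite vectors that we use form the polynomial ring $\C[w,z_1,\dots,z_4]$. The variables $w,z_1$ belong to $V_1$ and the others to $V_2$. The action of $\mathfrak g$ is the restriction of
\[
e_{ij}\mapsto z_i\partial_{z_j},\qquad e_{00}\mapsto-w\partial_w-1,\qquad e_{j0}\mapsto z_jw,\qquad e_{0j}\mapsto-\partial_{z_j}\partial_w\qquad(1\le i,j\le4).
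\]
Let $\xi_j$ be the basis of $(\mathfrak p^+)^*$ dual to the $e_{j0}$, and put
\[
\zeta=\sum_{i=1}^4 z_i\xi_i,\qquad \varphi=\zeta\cdot\sum_{j=1}^4z_ju_j^*\ \in\ (\mathfrak p^+)^*\otimes\cS_\infty\otimes U^* .
\]
This element is killed by the $e_{ij}$ and by $e_{00}$, so it is $C_\infty$-invariant. The operators $e_{0l}$ kill each $z_iz_j\otimes u_j^*$, while $e_{l0}u_j^*=-\delta_{lj}u_0^*$. Hence
\[
d\varphi=\zeta\wedge\zeta\cdot\Big(w\sum_{j=1}^4z_ju_j^*-u_0^*\Big)=0 .
\]
For $\Phi\in\cS_f$ fixed by $\Gamma_M$, the map $v\mapsto(g\mapsto\Theta(gv\otimes\Phi))$ therefore takes $\varphi$ to a closed $U^*$-valued $1$-form on $Y_M(\C)$. Let $c_\Phi$ be its class.

We take $\Phi=\phi\otimes\phi_2$, with $\phi_2$ chosen as follows. A symplectic basis of $\Oo_K^3\otimes\Z_{(p)}$ identifies $\cS_2$ with $\cS(\A^3)$. The vector $1$ of the Fock model becomes a multiple of $e^{\pi i\,x^t\Omega x}$, with $\operatorname{Im}\Omega>0$. Let $\phi_2$ be the characteristic function of $m\hat\Z^3$, with $m$ prime to $p$. The sum $\sum_{x\in m\Z^3}e^{\pi i\,x^t\Omega x}$ tends to $1$ as $m$ grows, so we may assume that $\Theta_2(1\otimes\phi_2)\neq0$. The $p$-component of $\Phi$ spans the line fixed by the self-dual lattice $\Lambda\otimes\Z_p$ in the Heisenberg group. The group $G(\Z_p)$ preserves this line and has no non-trivial smooth character, so it fixes $\Phi$. We can thus take $M$ prime to $p$.

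The projection $V_\C\to\langle u_0^*,u_1^*\rangle\simeq\C^2$ is given by an embedding of $K$ in $\C$. So it is induced by an element $u$ of $\Hom(\Oo_K,\Z)\otimes\C\subset\Hom(\iota^*\cA,E)\otimes\C$. Restricting $\varphi$ to $\mathfrak{sl}_2$ and applying $u$ leaves the single term $\xi_1\otimes z_1^2\otimes u_1^*$. The vector $z_1^2$ is a lowest weight vector of weight three, and an eigenvector for the rotations of $K\otimes\R$. In $\cS(K\otimes\R)$ it is therefore a non-zero multiple of $x^2e^{-2\pi|x|^2}$ or of $\bar x^2e^{-2\pi|x|^2}$. In the second case we replace $\phi(x)$ by $\phi(\bar x)$ in the definition of $\Phi$. Then $u_*\iota^*c_\Phi$ is a non-zero multiple of $\Theta_2(1\otimes\phi_2)[\theta_\phi]$.
\end{proof}

\subsection{Hasse invariants and the supersingular locus}
Put $Y=Y_{M,k}$. The Newton strata of $Y$ are described in \cite{BuW,VW}, and the sections below are instances of the generalised Hasse invariants of \cite{GN,Box}. The statement that we need has a short direct proof.

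Write $H^1_{\mathrm{dR}}(\cA/Y)=\cH_+\oplus\cH_-$ for the decomposition under $\Oo_K$, where the Hodge subbundles $\omega_+$ and $\omega_-$ have ranks $1$ and $4$. As $p$ is inert, Frobenius and Verschiebung induce maps $F:\cH_\mp^{(p)}\to\cH_\pm$ and $\mathrm V:\cH_\pm\to\cH_\mp^{(p)}$. They satisfy $\ker F=\operatorname{im}\mathrm V=\omega^{(p)}$ and $\ker \mathrm V=\operatorname{im}F$. Let
\[
h_1=\mathrm V^2:\omega_+\longrightarrow\omega_+^{(p^2)},
\]
and let $D\subset Y$ be its zero scheme. On $D$, the sheaf $\mathrm V(\omega_+)$ is contained in $\ker\mathrm V$, which $F$ identifies with $(\cH_+/\omega_+)^{(p^2)}$. Also $\mathrm V^2$ factors through $\cH_+/\omega_+$ there. So on $D$ we can define
\[
h_2=\mathrm V^2F^{-1}\mathrm V:\omega_+\longrightarrow\omega_+^{(p^4)} .
\]

\begin{lemma}\label{lemss}
The fibres of $\cA$ over $D$ have $p$-rank zero. Those over the zeros of $h_2$ are supersingular.
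\end{lemma}
\begin{proof}
Let $\mathbb D=\mathbb D_+\oplus\mathbb D_-$ be the Dieudonn\'e module at a point of $D(k)$. Let $x\in\mathbb D_+$ lift a generator of $\omega_+$, so that $\mathrm V\mathbb D_-=p\mathbb D_++Wx$. The operator $\Psi=F^{-1}\mathrm V=p^{-1}\mathrm V^2$ on $\mathbb D_+[1/p]$ satisfies
\[
\Psi\mathbb D_+\subset\mathbb D_++Wp^{-1}x .
\]
The vanishing of $h_1$ means that $\Psi x\in\mathbb D_+$. Then $\mathrm V^4\mathbb D_+\subset p\mathbb D_+$, which proves the first claim.

The vanishing of $h_2$ means that $\Psi^2x\in\mathbb D_+$. In this case $\Psi^3\mathbb D_+\subset p^{-1}\mathbb D_+$, so all slopes of $\Psi$ are at least $-1/3$. The sum of the negative slopes is an integer. So if there is a negative slope, there are at least three of them. By the symmetry of the Newton polygon there are then at least three positive slopes, which is impossible as $\mathbb D_+$ has rank $5$. Thus all slopes of $\Psi$ are zero.
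\end{proof}

\begin{prop}\label{propci}
There are an ample line bundle $L$ on $Y^*$ and sections $s_1,s_2\in H^0(Y^*,L)$ whose common zero scheme has dimension two, is contained in $Y$, and consists of supersingular points.
\end{prop}
\begin{proof}
The polarisation gives $\cH_-\simeq\cH_+^\vee$ and $\cH_-/\omega_-\simeq\omega_+^{-1}$, so that $\lambda\simeq\omega_+^2\otimes\det\cH_-$. The maps $F$ and $\mathrm V$ give $\det\cH_+\simeq(\det\cH_-)^p$. Hence $\lambda^{p+1}\simeq\omega_+^{2(p+1)}$, and powers of $h_1$ and $h_2$ are sections of powers of $\lambda$.

The image of $\iota$ contains points of positive $p$-rank, so $h_1\ne0$. By normality, a power $s_1$ of $h_1$ extends to a section of an ample line bundle on $Y^*$. Its zero locus has pure dimension three, so it is the closure of $D$. An abelian variety of $p$-rank zero has potentially good reduction \cite{Oort}. So $D$ is proper, and it is the zero locus of $s_1$.

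By Serre vanishing, a high power of $h_2$ lifts to a section $s_2$ on $Y^*$. If $s_2$ vanishes identically on some components of $D$, we replace it by $s_2^a+s'$ for large $a$, where $s'$ is generically non-zero on these components and vanishes on the others. By Lemma \ref{lemss}, the common zeros of $s_1$ and $s_2$ are supersingular. Taking powers, we may assume that $s_1$ and $s_2$ are sections of the same line bundle.
\end{proof}

\section{Lefschetz theorems}\label{seclef}

\subsection{Sections of abelian schemes}
We begin with supersingular families over a possibly singular base. The descent argument is of the kind used by Keel \cite{Keel} for line bundles over $\bar\Ff_p$.

\begin{prop}\label{propss}
Let $Z$ be a projective $k$-scheme of dimension at most two, and let $\cA\to Z$ be an abelian scheme with supersingular fibres. Then $\kappa:\cA(Z)\otimes\Q_\ell\to H^1(Z,V_\ell\cA)^{\Tate}$ is surjective.
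\end{prop}
\begin{proof}
Each geometric generic fibre of $\cA$ is isogenous to a fixed power $A_0$ of a supersingular elliptic curve over $k$ \cite{Oort}. Isogenies of abelian schemes extend from the generic point over a normal base \cite[I.2.7]{FC}. So there is a surjection $\nu:Z'\to Z$, with $Z'$ smooth and projective, such that $\nu^*\cA$ is isogenous to $A_0\times Z'$. On a connected component of $Z'$ with Albanese variety $J$, the map $\kappa$ is identified with
\[
\Hom(J,A_0)\otimes\Q_\ell\longrightarrow\Hom(V_\ell J,V_\ell A_0)^{\Tate}.
\]
This is an isomorphism by Tate's isogeny theorem and the semisimplicity of Frobenius \cite{Tat66a}.

Let $c\in H^1(Z,V_\ell\cA)^{\Tate}$, and put $Z''=(Z'\times_ZZ')_{\mathrm{red}}$. Let $R\subset\cA(Z')$ be the group of sections whose two pullbacks to $Z''$ agree. By Lemma \ref{lemkummer} applied to $Z''$, we have $\nu^*c\in\kappa(R\otimes\Q_\ell)$.

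Let $s\in R$, and let $\Sigma\subset\cA$ be its image with the reduced structure. The map $\Sigma\to Z$ is proper and bijective on geometric points, hence a finite universal homeomorphism. So for some $e$ there is a map $Z\to\Sigma$ whose two composites with it are the $e$-th powers of absolute Frobenius \cite[Proposition 6.6]{Kol}. This is a section of $\cA^{(p^e)}$ over $Z$. Applying the $e$-th iterate of Verschiebung, we obtain a section of $\cA$ over $Z$ whose pullback to $Z'$ is $p^es$. After subtracting a Kummer class from $c$, we may therefore assume that $\nu^*c=0$.

The kernel of $\nu^*$ on $H^1(Z,V_\ell\cA)$ is a quotient of $H^0(Z,V_\ell\cA\otimes(\nu_*\Q_\ell/\Q_\ell))$. This group embeds in a finite sum of stalks, so it is pure of weight $-1$. Hence $c=0$.
\end{proof}

The next result follows the pattern of Grothendieck's proof of the Lefschetz theorem for Picard groups.

\begin{thm}\label{thmmw}
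Let $Y^*$ be a projective variety of dimension $n\geq3$ over $k$, let $Y\subset Y^*$ be a smooth dense open subset and let $\cA\to Y$ be a projective abelian scheme. Let $s_1,\dots,s_{n-2}$ be sections of an ample line bundle $L$ on $Y^*$. Suppose that their common zero scheme $Z$ has dimension two and lies in $Y$, and that $\cA$ is supersingular over $Z$. Then
\[
\kappa:\cA(Y)\otimes\Q_\ell\longrightarrow H^1(Y,V_\ell\cA)^{\Tate}
\]
is an isomorphism.
\end{thm}
\begin{proof}
Choose three sections of a power of $L$ with no common zero on $Z$. Together with powers of the $s_i$ they define a finite surjection $Y^*\to\mathbb P^n$, and the support of $Z$ is the preimage of a plane. This has two consequences.

First, the preimage of a plane in any irreducible finite cover of $\mathbb P^n$ is connected \cite[Theorem 2.1]{FL}. Applying this to the normalisation of $Y^*$ in each connected finite \'etale cover of $Y$, we see that $Z$ is connected and that $\pi_1(Z)\to\pi_1(Y)$ is surjective. So $H^1(Y,V_\ell\cA)\to H^1(Z,V_\ell\cA)$ is injective.

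Second, every formal rational function on the completion $\hat Y$ of $Y$ along $Z$ is a rational function on $Y$. Indeed this property holds for a plane in $\mathbb P^n$, and it is preserved under proper surjective maps of varieties \cite[Theorems 3.3 and 2.7]{HM}.

By Lemma \ref{lemkummer} and Proposition \ref{propss}, it now suffices to show that a non-zero multiple of each $s\in\cA(Z)$ extends to $Y$. The ideal $\mathcal I$ of $Z$ is generated by a regular sequence, so $\mathcal I^j/\mathcal I^{j+1}$ is a direct sum of copies of $L^{-j}|_Z$. The obstruction to extending a section from $V(\mathcal I^j)$ to $V(\mathcal I^{j+1})$ is additive and lies in
\[
H^1(Z,\Lie\cA\otimes\mathcal I^j/\mathcal I^{j+1}).
\]
This group is killed by $p$. It vanishes for all $j$ larger than some $j_0$, since $Z$ is a projective Cohen--Macaulay surface. Therefore $p^{j_0}s$ extends to a section $\hat s$ over $\hat Y$.

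Embed $\cA$ in a projective space. The formal scheme $\hat Y$ is regular and connected, so the ratios of the coordinates of $\hat s$ are formal rational functions. Hence $\hat s$ is the completion of a rational section of $\cA$. A rational section of an abelian scheme over a smooth variety is everywhere defined, and this one restricts to $p^{j_0}s$ on $Z$.
\end{proof}

\subsection{Divisors on threefolds}
\subsubsection*{Line bundles on thickenings}
Let $Y$ be a smooth connected projective threefold over $k$, let $H$ be a very ample line bundle and let $Z=\sum m_iZ^i$ be a divisor in $|H|$. Write $Z_n$ for the subscheme $nZ$, and $(j)$ for a twist by $H^j$. Let $S_i\to Z^i$ be resolutions of singularities.

Let $N^1(Z)$ be the lattice of line bundles on $Z$ modulo numerical equivalence. Fix a basis $y_1,y_2,\dots$ of $N^1(Z)_\R$ consisting of ample classes, and put $\|x\|=\max_{i,j}|(x\cdot y_j)_{S_i}|$. This is a norm by the Hodge index theorem. A multiple of $H$ minus $y_j$ is nef. So if $x|_{S_i}\equiv B_i'-B_i$ with $B_i,B_i'$ effective for all $i$, then
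\begin{equation}\label{eq:norm}
\|x\|=O\Big(\sum_iH\cdot(B_i+B_i')\Big).
\end{equation}
Here and below, implied constants depend only on $Y$, $Z$ and the choices just made.

\begin{prop}\label{propeff}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $\delta\ge C$ and $n\geq C\delta$, and let $L\in\Pic(Z_n)$ satisfy $\|L|_Z\|\le\delta$. Then there is $\cN\in\Pic(Y)$ such that $\|L|_Z-\cN|_Z\|\le\epsilon\delta$.
\end{prop}

The proof extends a pencil from a divisor of large degree to the ambient variety, an idea that we take from Serrano \cite{Serrano}.

\begin{proof}
We will fix a large number $R$, and then assume that $\delta$ and $n/\delta$ are large in terms of $R$.

The scheme $Z$ is Gorenstein. By Fujita's vanishing theorem \cite{Fuj} and Serre duality, there is a constant $c$ such that, for $j\ge c\delta$, the classes $jH\pm L$ are nef, $L(j)|_Z$ has only $H^0$, and $L(-j)|_Z$ has only $H^2$. Riemann--Roch gives
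\begin{equation}\label{eq:h0}
h^0(Z,L(j))\le\tfrac12H^3(j+c\delta)^2+O(j)\qquad(j\ge c\delta).
\end{equation}
Since $h^0$ is non-decreasing and $h^2$ is non-increasing in $j$, all the numbers $h^i(Z,L(j))$ are $O(\delta^2)$ for $|j|\le c\delta$. In particular
\begin{equation}\label{eq:h1}
\sum_{j\in\Z}h^1(Z,L(j))=O(\delta^3).
\end{equation}

\emph{Step 1: most sections lift.} Put $a_0=\lceil R\delta\rceil$. For $2a_0-n<a\le2a_0$, let $n_a=n-2a_0+a$, and let $V_a$ be the image of $H^0(Z_{n_a},L(a))$ in $H^0(Z,L(a))$. The exact sequence
\begin{equation}\label{eq:ses}
0\to L(a-1)|_{Z_{n_a-1}}\to L(a)|_{Z_{n_a}}\to L(a)|_Z\to0
\end{equation}
shows that
\[
\codim V_a\le h^1(Z_{n_a-1},L(a-1))-h^1(Z_{n_a},L(a))+h^1(Z,L(a)).
\]
Summing over $a$ and using \eqref{eq:h1}, we find that $\sum_a\codim V_a=O(\delta^3)$. So we can fix $a\in(a_0,2a_0]$ with $\codim V_a=O(\delta^2/R)$. Put $M=L(a)$ and $m=n_a$. We take $R\ge2c$, so that $M-\frac a2H$ is nef.

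\emph{Step 2: the fixed part is small.} By Fujita's theorem, for large $R$ the map $H^0(Z,M)\to H^0(Z^i,M)$ is surjective and $M|_{Z^i}$ has no higher cohomology. The image of $V_a$ in $H^0(S_i,M)$ therefore has dimension at least
\[
\tfrac12(M^2)_{S_i}-O(a)-O(\delta^2/R).
\]
This is positive, as $(M^2)_{S_i}\ge a^2/4$. Let $B_i$ be the fixed divisor of this linear system on $S_i$. Then $M-B_i$ is nef, and its class has size $O(a)$. Adding a fixed very ample divisor and applying Fujita's theorem on $S_i$, we get
\[
h^0(S_i,M-B_i)\le\tfrac12(M-B_i)^2+O(a)\le\tfrac12M^2-\tfrac12M\cdot B_i+O(a).
\]
Since $M\cdot B_i\ge\frac a2H\cdot B_i$, the two estimates give
\begin{equation}\label{eq:fixed}
H\cdot B_i=O(1+\delta/R^2).
\end{equation}
Choose general sections $s_0,s_1\in H^0(Z_m,M)$. On each $S_i$ they are both non-zero and their common divisor is $B_i$.

\emph{Step 3: the pencil extends.} Put $b=10a$, and consider the map
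\[
H^0(Y,H^b)^{\oplus2}\to H^0(Z_m,M(b)),\qquad(P_0,P_1)\mapsto P_0s_1-P_1s_0 .
\]
The source has dimension $\frac{2000}6H^3a^3+O(a^2)$. Filtering as in \eqref{eq:ses} and using \eqref{eq:h0}, the target has dimension at most
\[
\sum_{j\le11a}h^0(Z,L(j))\le\tfrac16H^3(11a+c\delta)^3+O(a^2+\delta^3).
\]
As $11^3<2000$, the kernel is non-zero when $R$ and $\delta$ are large. Write a non-zero element of it as $(g\sigma_0,g\sigma_1)$, where $\sigma_0,\sigma_1$ are sections of a line bundle $\cN'$ on $Y$ with no common divisor. The order of $g$ along each $Z^i$ is at most $bH^3$, and the schemes $Z_j$ have no embedded points. So
\begin{equation}\label{eq:rel}
\sigma_0s_1=\sigma_1s_0\quad\text{on }Z_{m'},\qquad m'=m-bH^3\ge n/2 .
\end{equation}
At each generic point of $Z$, both $s_0,s_1$ and at least one of $\sigma_0,\sigma_1$ are units. Hence all four are units. Let $B_i'$ be the common divisor of $\sigma_0$ and $\sigma_1$ on $S_i$. By \eqref{eq:rel},
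\begin{equation}\label{eq:diff}
(\cN'-M)|_{S_i}\sim B_i'-B_i .
\end{equation}

\emph{Step 4: the extension has a small fixed part on $Z$.} Let $T\in|H|$ be general, and let $\Gamma=T\cap Z_{m'}$. The four sections are non-zero-divisors on the curve $\Gamma$. By \eqref{eq:rel}, the maps
\[
(s_0,s_1):\Oo_\Gamma^2\to M|_\Gamma,\qquad(\sigma_0,\sigma_1):\Oo_\Gamma^2\to\cN'|_\Gamma
\]
have the same kernel, hence isomorphic images. So $\deg\cN'|_\Gamma-\deg M|_\Gamma$ is at most the length of the cokernel of the second map. This is at most the length of the common zero scheme of $\sigma_0,\sigma_1$ on $T$, which is $\cN'^2\cdot H$. As $\cN'|_T$ is nef and $bH-\cN'$ is effective, we have $\cN'^2\cdot H\le b^2H^3$. By \eqref{eq:diff} this reads
\[
m'\sum_im_i\,H\cdot(B_i'-B_i)\le b^2H^3 .
\]
Combining this with \eqref{eq:norm}, \eqref{eq:fixed} and \eqref{eq:diff}, we obtain
\[
\|\cN'|_Z-M|_Z\|=O(1+\delta/R^2+R^2\delta^2/n).
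\]
Choosing first $R$ and then $C$, we can make this smaller than $\epsilon\delta$. We take $\cN=\cN'(-a)$.
\end{proof}

\subsubsection*{Algebraicity of Tate classes}
We now work over $\Ff_q$. For a scheme $T$, put
\[
\mathrm B(T)=\Hom(\Q_p/\Z_p,H^2_{\text{\'et}}(T,\Gm)).
\]
This group is torsion-free. If $T$ is projective over $\Ff_q$, then $\Pic(T)$ is finitely generated, and the Kummer sequence gives an exact sequence
\begin{equation}\label{eq:flat}
0\to\Pic(T)\otimes\Z_p\to\varprojlim_jH^2_{\mathrm{fl}}(T,\mu_{p^j})\to\mathrm B(T).
\end{equation}

\begin{lemma}\label{lembr}
Let $T$ be a projective $\Ff_q$-scheme of pure dimension two, and let $S\to T_{\mathrm{red}}$ be a resolution of singularities. Then $\mathrm B(T)\to\mathrm B(S)$ is injective.
\end{lemma}
\begin{proof}
Let $T'$ be the normalisation of $T_{\mathrm{red}}$. It suffices to show that each map in $S\to T'\to T_{\mathrm{red}}\to T$ has finitely generated kernel on $H^2(-,\Gm)$.

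For $T_{\mathrm{red}}\to T$ the kernel is finite, since coherent cohomology groups are finite.

For $T'\to T_{\mathrm{red}}$, let $C\subset T_{\mathrm{red}}$ and $C'\subset T'$ be the conductor subschemes, which have dimension at most one. The conductor square gives an exact sequence
\[
\Pic(C')\to H^2(T_{\mathrm{red}},\Gm)\to H^2(T',\Gm)\oplus H^2(C,\Gm).
\]
The first group is finitely generated, and $H^2(C,\Gm)=0$ by \cite[Theorem 5.6.1]{CTS}.

For $\pi:S\to T'$ the kernel is a quotient of $H^0(T',R^1\pi_*\Gm)$. Choose an effective exceptional divisor $D$ such that $-D$ is $\pi$-ample and $H^1(D,\Oo(-jD))=0$ for all $j\geq1$. A trivialisation of a line bundle on $D_k$ extends to all the $jD_k$. By the theorem on formal functions, $H^0(T',R^1\pi_*\Gm)$ thus embeds in the Galois invariants of $\Pic(D_k)$, which are finitely generated.
\end{proof}

\begin{thm}\label{thmlef}
Let $Y$ be a smooth projective geometrically connected threefold over $\Ff_q$, let $Z\subset Y$ be an ample effective divisor and let $S\to Z_{\mathrm{red}}$ be a resolution of singularities. Let $c\in H^2_{\cris}(Y)^{F=p}$. If $c|_S$ comes from $\Pic(S)\otimes\Q_p$, then $c$ comes from $\Pic(Y)\otimes\Q_p$.
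\end{thm}
\begin{proof}
We may replace $Z$ by a multiple, and so assume that it is very ample. By (T3) we may assume that $c$ comes from a class $\tilde c\in\varprojlim H^2_{\mathrm{fl}}(Y,\mu_{p^j})$, whose image in $\mathrm B(S)$ is zero. By Lemma \ref{lembr} its image in $\mathrm B(Z_n)$ is zero for all $n$. So \eqref{eq:flat} shows that $\tilde c|_Z$ is an element $x\in\Pic(Z)\otimes\Z_p$ which lifts to $\Pic(Z_n)\otimes\Z_p$ for all $n$.

Let $Q$ be the quotient of $N^1(Z_k)_\R$ by the span of $\Pic(Y_k)$, with the quotient norm. Let $P_n\subset Q$ be the image of $\Pic(Z_n)$. It is a discrete subgroup. Put $P=P_1$ and let $r$ be its rank. The $e$-th power of the absolute Frobenius of $Z_{p^e}$ factors through $Z$. So the $p^e$-th power of any line bundle on $Z$ extends to $Z_{p^e}$, and
\[
p^eP\subset P_{p^e}\subset P .
\]

We claim that the image $\bar x$ of $x$ in $P\otimes\Z_p$ is zero. Suppose that it is not. Since $P_{p^e}\otimes\Z_p$ contains $\bar x$, the index of $P_{p^e}$ in $P$ is $O(p^{e(r-1)})$, the constant now depending on $\bar x$. By Minkowski's theorem there are non-zero vectors $v_e\in P_{p^e}$ with $\|v_e\|=o(p^e)$. Replacing them by suitable multiples, we may also assume that $\|v_e\|\to\infty$. After twisting by an element of $\Pic(Y_k)$, for large $e$ we can represent $v_e$ by a line bundle $L$ on $Z_{p^e,k}$ with $\|L|_Z\|\le2\|v_e\|$. Proposition \ref{propeff}, with $\epsilon=1/4$ and $\delta=2\|v_e\|$, gives $\|v_e\|\le\frac12\|v_e\|$ for large $e$. This contradiction proves the claim.

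Hence there is $y\in\Pic(Y_k)\otimes\Q_p$ such that $c-y\in H^2_{\cris}(Y_k)$ pulls back to zero under each map $\nu_i:S_i\to Y_k$, where the $S_i$ are the components of $S_k$. Then
\[
(c-y)\cup[Z]=\sum_im_i\,\nu_{i*}\nu_i^*(c-y)=0 .
\]
By the hard Lefschetz theorem in crystalline cohomology \cite{KM}, we have $c=y$. Averaging $y$ over its Galois conjugates concludes the proof.
\end{proof}

\section{The Tate conjecture}\label{sectate}

\subsection{Elliptic modular surfaces}

\begin{prop}\label{propcm}
The space $(\PP_N^{\mathrm{CM}})^{\Tate}$ is contained in $\kappa(E(k(X_N))\otimes\C)$.
\end{prop}
\begin{proof}
Let $\HH=\varinjlim_{p\nmid M}\HH_M$, and let $\mathbf M\subset\HH$ be the span of the Kummer classes. By averaging over the Galois groups of the covers $X_M\to X_N$, we see that $\mathbf M\cap\HH_N=\kappa(E(k(X_N))\otimes\C)$. By \eqref{eq:cmtate}, we have to show that $\pr(\PP_{N,K})\subset\mathbf M$ when $p$ is inert in $K$.

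Let $\phi$ be a Schwartz function on $\A_{K,f}$ which is unramified at $p$, and write $[\theta_\phi]=u_*\iota^*c$ as in Proposition \ref{proptheta}. By Proposition \ref{propci} and Theorem \ref{thmmw}, the class $\pr(c)$ is a linear combination of Kummer classes of sections of $\cA$ over $Y_{M,k}$. Therefore
\[
\pr[\theta_\phi]=u_*\iota^*\pr(c)\in\mathbf M .
\]
In the same way $\pr\overline{[\theta_\phi]}\in\mathbf M$.

Let $t$ be a positive rational number prime to $p$. The substitution $\tau\mapsto t\tau$ comes from a morphism of modular curves over $W$ and a prime-to-$p$ isogeny of the universal curves. Its action on $\HH$ thus commutes with $\pr$ and preserves $\mathbf M$. It remains to see that every newform $g$ of weight three and level prime to $p$ with CM by $K$ is a linear combination of forms $\theta_\phi(t\tau)$.

We have $g=\sum_{\mathfrak a}\chi(\mathfrak a)e^{2\pi i\Nm(\mathfrak a)\tau}$, where $\chi$ is a Hecke character of conductor $\mathfrak f$ prime to $p$, and $\chi((x))=\chi_0(x)x^2$ for a Dirichlet character $\chi_0$ modulo $\mathfrak f$ \cite{Rib}. Let $\mathfrak b$ run over integral representatives, prime to $p\mathfrak f$, of the ideal classes of $K$. Writing $\mathfrak a=x\mathfrak b^{-1}$ with $x\in\mathfrak b$, we find
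\[
g(\tau)=\frac1{\#\Oo_K^\times}\sum_{\mathfrak b}\chi(\mathfrak b)^{-1}\,\theta_{\chi_01_{\mathfrak b}}\big(\tau/\Nm(\mathfrak b)\big).\qedhere
\]
\end{proof}

\begin{thm}\label{thmell}
Let $p\nmid 2N$. Then
\[
\rank E(k(X_N))\geq 2\sum_{K:\ p\text{ inert in }K}\dim S_3(N)_K .
\]
For $p$ outside a set of density zero, equality holds, $\bar E_N$ satisfies the Tate conjecture over every finite field $\Ff_q\subset k$ containing the $N$-th roots of unity, and $E/\Ff_q(X_N)$ satisfies the full conjecture of Birch and Swinnerton-Dyer.
\end{thm}
\begin{proof}
The inequality follows from Proposition \ref{propcm}, \eqref{eq:dec} and \eqref{eq:cmtate}.

Let $g$ be one of the finitely many newforms without CM which contribute to $\PP_N$, and let $\alpha,\beta$ be the roots of its Hecke polynomial at $p$. If $\alpha/p$ is a root of unity, then so is $\alpha/\beta$, and its order is bounded in terms of $g$. The Zariski closure of the image of $\rho_g$ is $\mathrm{GL}_2$. So the primes for which this happens have density zero, by the Chebotarev theorem for $\ell$-adic representations \cite{Serre}.

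For all other primes, $\PP_N^{\Tate}=(\PP_N^{\mathrm{CM}})^{\Tate}$. By \eqref{eq:surf} all Kummer classes lie in $\PP_N$, so Lemma \ref{lemkummer} gives the equality. By \eqref{eq:surf} and Proposition \ref{propcm}, every Tate class in $H^2(\bar E_{N,k},\Q_\ell(1))$ is algebraic. The last assertion follows by \cite{Tat66b,Mil75,KT}.
\end{proof}

\subsection{Siegel modular threefolds}
Let $i:B\to\bar A_N$ be the normalisation of a boundary component. To control $i^*$, we detect holomorphic forms on translates of a Shimura subvariety, as in the work of Oda \cite{Oda}.

\begin{lemma}\label{lembdry}
The image of $H^2(\bar A_N(\C),\C)\xrightarrow{i^*}H^2(B(\C),\C)\to\PP_N$ is contained in $\PP_N^{\mathrm{CM}}$.
\end{lemma}
\begin{proof}
Let $\mathfrak H^2\subset\mathfrak H_2$ be the locus of diagonal matrices in the Siegel upper half-space. Suppose that a holomorphic $2$-form on $\mathfrak H_2$ pulls back to zero on all the $\Sp_4(\Q)$-translates of $\mathfrak H^2$. By density it does so on all the $\Sp_4(\R)$-translates. The stabiliser $\mathrm U(2)$ of a point acts irreducibly on the second exterior power of the tangent space, so the form is zero.

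Hence there are finitely many morphisms $S_j\to\bar A_N$, defined over $\bar\Q$, from blow-ups of products of compact modular curves, which are jointly injective on $H^{2,0}$. The kernel of $H^2(\bar A_N,\Q)\to\bigoplus_jH^2(S_j,\Q)$ has Hodge type $(1,1)$, so it is spanned by divisors. It follows that, for a sufficiently small open subgroup $\mathcal G$ of the Galois group of $\Q$, every two-dimensional irreducible constituent of $H^2(\bar A_{N,\bar\Q},\bar\Q_\ell)$ occurs in $\rho_f\otimes\rho_{f'}$, for some newforms $f,f'$ of weight two.

Suppose that neither $f$ nor $f'$ has CM. The derived group of the connected monodromy group of $\rho_f\oplus\rho_{f'}$ is then either $\SL_2\times\SL_2$ or the graph of an automorphism of $\SL_2$. So the constituents of $\rho_f\otimes\rho_{f'}$ have dimension $1$, $3$ or $4$. If $f$ has CM, then $\rho_f|_{\mathcal G}$ is a sum of two characters, and a two-dimensional constituent is a twist of $\rho_{f'}$. Its Hodge--Tate weights differ by one.

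On the other hand, the constituents of $\PP'_N$ as a representation of $\mathcal G$ are two-dimensional, with Hodge--Tate weights differing by two. So the map from $H^2(\bar A_N)$ to $\PP_N'$ is zero.
\end{proof}

\begin{thm}\label{thmsiegel}
Let $p\nmid 2N$, and let $\Ff_q\subset k$ contain the $N$-th roots of unity. Then $\bar A_N/\Ff_q$, and every smooth projective threefold over $\Ff_q$ dominated by it, satisfies the Tate conjecture in every codimension and for every $\ell\neq p$.
\end{thm}
\begin{proof}
On a threefold, the case of codimension two follows from that of divisors by the hard Lefschetz theorem. By (T1) and (T2), it is enough to show that every $c\in H^2_{\cris}(\bar A_{N,\Ff_q})^{F=p}$ is algebraic, and we may enlarge $q=p^a$ so that all the objects below are defined over $\Ff_q$.

We apply Theorem \ref{thmlef} to the divisor of Lemma \ref{lemample}. By (T2), the pullback of $c$ to a resolution of a component dominated by a product of curves is algebraic. It remains to show that $i^*c$ is algebraic for each boundary surface $B$.

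For each cohomology theory, let $\bar H$ be the quotient of $H^2(B)$ by the span of $\NS_0(B)$. The Hecke operators at primes $r\equiv1\bmod N$, with $r\ne p$, are induced by correspondences on $E$ over $W$. The closures of these in $B\times B$ preserve $\NS_0(B)$, and so act on $\bar H$. By $\S$\ref{secmod}, a polynomial $e$ in them with rational coefficients acts in Betti cohomology as the projection onto $\PP_N^{\mathrm{CM}}$. We compare Betti with de Rham cohomology, and de Rham with crystalline cohomology \cite{BO}. This shows that $e$ is an idempotent on $\bar H_{\cris}$ and, by Lemma \ref{lembdry}, that the image of $i^*c$ lies in $e\bar H_{\cris}$.

By \cite[Theorem 2]{KM}, the traces of the correspondences $F^{aj}\circ e$ on $H^2(B)$ are the same in crystalline and in $\ell$-adic cohomology, for all $j\geq0$. The same is then true on $\bar H$. So the generalised eigenspaces of $F^a$ for the eigenvalue $q$ in $e\bar H_{\cris}$ and in $e\bar H_\ell$ have the same dimension. By Proposition \ref{propcm} and \eqref{eq:surf}, the second one is spanned by $e(\NS(B_k)_\Q/\NS_0(B))$. In both theories the cycle class map is injective on $\NS(B_k)$ tensored with the coefficient field, so the first one is spanned by the same classes.

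Thus $i^*c$ is a linear combination of divisor classes with coefficients in $W(\Ff_q)[1/p]$. As it satisfies $F=p$, the coefficients lie in $\Q_p$.
\end{proof}

\end{document}
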